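\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\st}{\operatorname{st}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We disprove the conjecture of Khovanskii-Novikov, that a convex-concave subset of real projective space contains a projective subspace of the expected dimension, in every case left open by their theorem in $\RP^3$. It follows that Arnold's conjecture on hypersurfaces of constant signature fails in every dimension at least four, even among deformations of a quadric. We also show that both conjectures hold under a pinching condition, whose logarithmic dependence on the dimension is sharp.
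\end{abstract}

\title[Convex-Concave Sets and Harmonic Interpolation]{Convex-Concave Sets, Harmonic Interpolation\\ and the Conjectures of Arnold and Khovanskii-Novikov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hypersurfaces of Constant Signature}

Write points of $\RP^{n+m-1}$ as $[x:p]$ with $x\in\R^n$ and $p\in\R^m$, and consider the quadric
$$Q=\{[x:p] : |p|=|x|\}.$$
Its second fundamental form has $m-1$ positive and $n-1$ negative directions at every point. On one side of $Q$ lies the subspace $\{p=0\}\simeq\RP^{n-1}$, and on the other lies
$$L:=\{x=0\}\simeq \RP^{m-1}.$$

Arnold conjectured that these subspaces are forced by the signature \cite{Arnold}, \cite[Problem 1987-4]{ArnoldProblems}. That is, a closed connected hypersurface whose second fundamental form is everywhere non-degenerate, with the same signature as that of $Q$, should separate an $\RP^{n-1}$ from an $\RP^{m-1}$. When the form is definite, this is the classical fact that a closed locally convex hypersurface misses a hyperplane and surrounds a point.

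\subsection{Convex-Concave Sets}

Khovanskii and Novikov \cite{KNduality,KNline} isolated a version of this problem that belongs to convex geometry. They assume that the subspace $L$ is already given and that the other side of the hypersurface is fibered by convex sets.

\begin{definition}\label{def:family}
A \emph{convex-concave family} is a collection of non-empty compact convex sets $A_x\subset\R^m$, for $x\in\R^n$, such that
$$A_{tx}=tA_x \quad\text{and}\quad A_{x+x'}\subset A_x+A_{x'}\qquad\text{for all } t\in\R \text{ and } x,x'\in\R^n.$$
The associated \emph{convex-concave set} of type $(n,m)$ is
$$\A=\{[x:p] : x\neq 0 \text{ and } p\in A_x\}\subset \RP^{n+m-1}.$$
\end{definition}

These are the $L$-convex-concave sets of \cite{KNduality} (see Remark \ref{rmk:KNdefinition}). Taking $A_x$ to be the ball of radius $|x|$ gives the solid quadric.

\begin{conjecture}[Khovanskii-Novikov]\label{conj:KN}
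Every convex-concave set of type $(n,m)$ contains a projective subspace of dimension $n-1$. Equivalently, there is a linear map $T:\R^n\to\R^m$ with $Tx\in A_x$ for all $x$.
\end{conjecture}

This is trivial when $n=1$, and when $m=1$ it is the Hahn-Banach Theorem. The main theorem of \cite{KNline} is that it holds when $n=m=2$, so a convex-concave set in $\RP^3$ contains a line. To our knowledge all other cases were open. We will prove that the conjecture fails in each of them.

\begin{theorem}[Resolution of the Khovanskii-Novikov Conjecture]\label{thm:main}
Suppose $n,m\ge 2$ and $(n,m)\neq(2,2)$. Then there is a convex-concave set of type $(n,m)$ that contains no projective subspace of dimension $n-1$. Thus Conjecture \ref{conj:KN} is true if and only if $n=1$, or $m=1$, or $n=m=2$.
\end{theorem}

The first case is a subset of $\RP^4$ that contains no line, and it is given by an explicit formula. Our examples can be made smooth, which gives the following.

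\begin{theorem}[Failure of Arnold's Conjecture for Deformations of a Quadric]\label{thm:arnold}
Suppose $n,m\ge 2$ and $(n,m)\neq(2,2)$. There is a smooth isotopy of hypersurfaces $\Sigma_s\subset\RP^{n+m-1}$, for $s\in[0,1]$, such that
\begin{enumerate}
\item $\Sigma_0=Q$, and each $\Sigma_s$ bounds a convex-concave set $\A_s$ of type $(n,m)$.
\item The second fundamental form of each $\Sigma_s$ is everywhere non-degenerate.
\item $\A_1$ contains no projective subspace of dimension $n-1$.
\end{enumerate}
\end{theorem}

One might hope that a subspace of somewhat smaller dimension always survives. This too is false.

\begin{theorem}[Convex-Concave Sets without Lines]\label{thm:nolines}
If $n\ge 2$ and $m\ge 6n-9$, then in Theorems \ref{thm:main} and \ref{thm:arnold} we can arrange that the set contains no projective line at all.
\end{theorem}

\subsection{Harmonic Interpolation}

Our setup resembles that in the work of Ross and Witt Nystr\"om \cite{RWN} on families of convex sets over a base of higher dimension. They show that the Legendre transform along the fibers turns a curvature condition on the total space into a condition on the base, one for each covector. For convex sets the transform is the support function
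$$h(x,u)=\sup_{p\in A_x}\langle p,u\rangle,$$
which is linear under Minkowski-addition. So families can be added and integrated fiber by fiber without losing the curvature condition.

For the families in \cite{RWN} the function $h$ is superharmonic in $x$, whereas for ours it is convex in $x$. Conjecture \ref{conj:KN} then asks whether a function that is convex in each variable lies above a bilinear form. The linear structure is what makes our counterexample possible. We start with a very degenerate family, add a term that is linear in exactly the degenerate directions, and absorb the errors with a family of balls.

There is also a canonical candidate for the map $T$. Let $d\mu_x$ be the harmonic measure of the unit sphere with respect to a point $x$ of the unit ball. The \emph{harmonic interpolation} of \cite{RWN} is the Minkowski integral
$$\widehat A_x=\int_{S^{n-1}}A_\tau\,d\mu_x(\tau).$$
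The Steiner point of $\widehat A_x$ is a harmonic function of $x$, and we let $T_h$ be its differential at the origin.

\begin{definition}\label{def:pinched}
Let $n,m\ge2$ and $0\le\eta<1$. We say a family is \emph{$\eta$-pinched} if $h$ is smooth for $x,u\neq0$ and, for all unit vectors $x$ and $u$, the eigenvalues of $\Hess_xh|_{x^\perp}$ and of $\Hess_uh|_{u^\perp}$ lie in $[1-\eta,1+\eta]$.
\end{definition}

The solid quadric is $0$-pinched.

\begin{theorem}[Pinching Theorem]\label{thm:pinching}
Let $N=\min\{n,m\}\ge 2$.
\begin{enumerate}
\item If a convex-concave family is $\eta$-pinched with $\eta\le 2/(6+\log N)$, then $T_hx\in A_x$ for all $x$. In particular $\A$ contains a projective subspace of dimension $n-1$.
\item If $N\ge 1100$, there is a $(7/\log N)$-pinched convex-concave family for which $\A$ contains no projective subspace of dimension $n-1$.
\end{enumerate}
\end{theorem}

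\subsection{Comparison with other work}

The closest work is that of Khovanskii and Novikov. Besides the theorem in $\RP^3$, whose proof is partly computer assisted, they introduce in \cite{KNduality} a duality that exchanges the types $(n,m)$ and $(m,n)$. For us this is the exchange of $x$ and $u$. In \cite{KNaffine} they construct a convex-concave subset of $\R^3$ that contains no line. That set is not compact, and by \cite{KNline} it has no projective analog.

If no restriction is put on the topology of the hypersurface, there is a simple counterexample to Arnold's conjecture in $\RP^4$. A thin tube around the Veronese surface is one of Cartan's isoparametric hypersurfaces \cite{Cartan}. It has signature $(2,1)$ and its interior contains no line. We believe this example is known (we recall it being attributed to Kontsevich) and claim no credit for it. Its fundamental group is finite, so it is not diffeomorphic to the corresponding quadric and has no bearing on the theorems above.

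The fiberwise duality and Minkowski integrals also appear in \cite{RWN}, from which we take the definition of harmonic interpolation. The language of Dirichlet sets is due to Harvey-Lawson \cite{HL}. We do not need the Prekopa Theorem of \cite{RWN}.

Set-valued maps as in Definition \ref{def:family} appear in nonsmooth analysis as the odd fans of Ioffe \cite{Ioffe}. The example in Theorem \ref{thm:pinching}(2) is a smoothed form of the Kalton-Peck map \cite{KP}, built from the classical function $ab\log(a^2+b^2)$. Testing such a map on coordinate vectors and sign vectors is standard in the theory of twisted sums. The use of Wronskians in the proof of Theorem \ref{thm:nolines} is borrowed from the theory of subspace designs \cite{GK}.

\subsection{Future Directions}

We do not settle Arnold's conjecture for general saddle-shaped tori in $\RP^3$. By \cite{KNline}, a counterexample there cannot bound a convex-concave set. We also do not know the smallest $m$ for which Theorem \ref{thm:nolines} holds.

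\subsection{Organization}

In \S\ref{sec:background} we translate the problem into one about support functions, and in \S\ref{sec:hypersurfaces} we relate this to the second fundamental form. The example in $\RP^4$ is given in \S\ref{sec:example}. From it we deduce Theorems \ref{thm:main}, \ref{thm:arnold} and \ref{thm:nolines} in \S\ref{sec:higher}. The two halves of Theorem \ref{thm:pinching} are proved in \S\ref{sec:harmonic} and \S\ref{sec:sharp}.

\section{Background on Families of Convex Sets}\label{sec:background}

\subsection{Support Functions}

A function is \emph{sublinear} if it is convex and positively homogeneous of degree one. The finite sublinear functions on $\R^m$ are precisely the support functions of non-empty compact convex sets. Under this correspondence, Minkowski-addition and inclusion of sets become addition and comparison of functions \cite[\S1.7]{Schneider}.

We will repeatedly use the following test. Let $f$ be positively homogeneous of degree one and smooth away from the origin. For orthonormal vectors $x,v$ set $G(\theta)=f(x\cos\theta+v\sin\theta)$. Then
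\begin{equation}\label{eq:circle}
G''(0)+G(0)=\Hess f(x)(v,v).
\end{equation}
So in dimension at least two, $f$ is convex if and only if $G''+G\ge0$ along every great circle.

\subsection{Legendre Duality}

\begin{definition}
Let $\CC_{n,m}$ be the set of functions $h:\R^n\times\R^m\to\R$ that are sublinear in each variable separately and satisfy
\begin{equation}\label{eq:symmetry}
h(-x,u)=h(x,-u).
\end{equation}
\end{definition}

Expanding $x$ and $u$ in bases shows that any such $h$ satisfies $|h(x,u)|\le C|x||u|$ for some constant $C$. Subadditivity then shows that $h$ is continuous.

\begin{proposition}\label{prop:duality}
Taking support functions is a bijection between convex-concave families and $\CC_{n,m}$. The set $\A(h)$ associated to $h\in\CC_{n,m}$ is compact. It contains a projective subspace of dimension $k-1$ if and only if there are a $k$-dimensional subspace $E\subset\R^n$ and a linear map $T:E\to\R^m$ with
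\begin{equation}\label{eq:minorant}
\langle Tx,u\rangle\le h(x,u)\quad\text{for all } x\in E\text{ and } u\in\R^m.
\end{equation}
\end{proposition}

\begin{proof}
The conditions $A_{tx}=tA_x$ for $t\ge 0$ and $A_{x+x'}\subset A_x+A_{x'}$ say that $h$ is sublinear in $x$. The condition $A_{-x}=-A_x$ is \eqref{eq:symmetry}. Compactness holds because $\A(h)$ is the image of the compact set $\{(x,p):|x|=1,\ p\in A_x\}$.

Since $\A(h)$ is disjoint from $L$, any subspace contained in it is the projectivized graph of a linear map $T:E\to\R^m$. Finally, $Tx\in A_x$ for all $x\in E$ is equivalent to \eqref{eq:minorant}.
\end{proof}

\begin{remark}[Comparison with the original definition]\label{rmk:KNdefinition}
Khovanskii-Novikov consider closed sets $\A$ disjoint from $L$ that have two properties. First, the sections of $\A$ by subspaces of dimension $\dim L+1$ containing $L$ are convex. These sections are our sets $A_x$. Second, the image of $\A$ under projection from any hyperplane of $L$ has open convex complement. Such a projection has the form $[x:p]\mapsto[x:\langle p,u\rangle]$. By \eqref{eq:symmetry}, the complement of the image is the projectivization of the cone $\{(x,s):s>h(x,u)\}$. This is convex precisely when $h(\cdot,u)$ is sublinear, so the two definitions agree.
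\end{remark}

For smooth $h$, separate convexity says that both diagonal blocks of the Hessian are positive semidefinite. Such matrices form a convex Dirichlet set that is a cone over $0$. Correspondingly, $\CC_{n,m}$ has the following properties, each immediate from the definition.

\begin{lemma}\label{lem:operations}\
\begin{enumerate}
\item (Minkowski integrals) $\CC_{n,m}$ is a convex cone that is closed under pointwise limits, and so under averaging.
\item (Linear maps) If $h\in\CC_{n,m}$, and $P:\R^{n'}\to\R^n$ and $P':\R^{m'}\to\R^m$ are linear, then $h(Px,P'u)$ lies in $\CC_{n',m'}$.
\item (Duality) If $h\in\CC_{n,m}$, then $(u,x)\mapsto h(x,u)$ lies in $\CC_{m,n}$.
\end{enumerate}
\end{lemma}

\section{Convex-Concave Hypersurfaces}\label{sec:hypersurfaces}

Throughout this section $n,m\ge2$.

\begin{definition}
We say $h\in\CC_{n,m}$ is \emph{strict} if it is smooth for $x,u\neq0$, and both $\Hess_xh|_{x^\perp}$ and $\Hess_uh|_{u^\perp}$ are positive definite there.
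\end{definition}

\begin{proposition}\label{prop:hypersurface}
If $h$ is strict, then $\partial\A(h)$ is a smooth connected hypersurface whose second fundamental form has $m-1$ positive and $n-1$ negative directions everywhere. Moreover it is smoothly isotopic to $Q$ through hypersurfaces of this kind.
\end{proposition}

\begin{proof}
Since $\Hess_uh|_{u^\perp}>0$, each $A_x$ with $x\ne 0$ has non-empty interior, and $u\mapsto\nabla_uh(x,u)$ is a diffeomorphism from $S^{m-1}$ to $\partial A_x$ \cite[\S2.5]{Schneider}. Put
$$z(x,u)=(x,\nabla_uh(x,u))\quad\text{for }(x,u)\in S^{n-1}\times S^{m-1}.$$
By \eqref{eq:symmetry} we have $z(-x,-u)=-z(x,u)$. So $[z]$ is a bijection from the connected manifold $(S^{n-1}\times S^{m-1})/\pm$ to $\partial\A(h)$.

This map is an immersion. Indeed, suppose $dz$ is a multiple of $z$. As $dx\perp x$, this forces $dx=0$ and $dz=0$. Then $h_{uu}du=0$, and so $du=0$.

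Now let $\xi=(-\nabla_xh,u)$. Euler's identity gives $\langle\xi,z\rangle=0$ and $\langle\xi,dz\rangle=0$, so $\xi$ is the outward conormal. Up to a positive factor, the second fundamental form is
\begin{align*}
\langle d\xi,dz\rangle&=-\langle h_{xx}dx+h_{xu}du,\,dx\rangle+\langle du,\,h_{ux}dx+h_{uu}du\rangle\\
&=\langle h_{uu}du,du\rangle-\langle h_{xx}dx,dx\rangle,
\end{align*}
which has the stated signature.

Finally, the Minkowski interpolation $h_s=(1-s)|x||u|+sh$ is strict for all $s\in[0,1]$, and $\partial\A(h_0)=Q$. The corresponding maps $[z_s]$ give the isotopy.
\end{proof}

\begin{proposition}[Smoothing]\label{prop:smoothing}
Suppose $h\in\CC_{n,m}$ and that $\A(h)$ contains no projective subspace of dimension $k-1$. Then there is a strict $\tilde h\in\CC_{n,m}$ with the same property.
\end{proposition}

\begin{proof}
The compact sets $\A(h+\delta|x||u|)$ decrease to $\A(h)$ as $\delta\searrow0$. By compactness of the Grassmannian, there is a $\delta>0$ such that $\A(h+2\delta|x||u|)$ contains no subspace of dimension $k-1$.

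Let $\chi$ be a smooth probability density on $SO(n)\times SO(m)$, and consider the Minkowski integral
$$h_\chi(x,u)=\int h(Rx,R'u)\,\chi(R,R')\,dR\,dR'.$$
This lies in $\CC_{n,m}$ by Lemma \ref{lem:operations}. Rotating $x$ and $u$ has the same effect as translating $\chi$, so $h_\chi$ is smooth for $x,u\neq0$. If $\chi$ is supported close enough to the identity, then $h_\chi\le h+\delta|x||u|$. Thus $\tilde h=h_\chi+\delta|x||u|$ is strict, and $\A(\tilde h)\subset\A(h+2\delta|x||u|)$.
\end{proof}

\section{An Explicit Example in Dimension Four}\label{sec:example}

We now take $n=2$ and $m=3$. Identify $\R^2$ with $\C$ and $\R^3$ with $\R\times\C$, and write $u=(\alpha,\beta)$, so that $|u|^2=\alpha^2+|\beta|^2$. Set
$$y=\alpha x+\beta\bar x,$$
which is real-bilinear in $(x,u)$. Define
\begin{equation}\label{eq:w}
w(x,u)=\frac{x^2}{|x|^2}\,\frac{y^2}{\bar y}-\frac{\beta x^3}{|x|^2},
\end{equation}
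where $y^2/\bar y$ is taken to be $0$ when $y=0$, and $w(0,u)=0$. Then $w$ is continuous, and it is odd and homogeneous of degree one in each variable. Our example is
\begin{equation}\label{eq:h0}
h_*(x,u)=264\,|y|+\Re w(x,u)+\tfrac12|x||u|.
\end{equation}

\begin{theorem}\label{thm:example}
The function $h_*$ lies in $\CC_{2,3}$, and the set $\A(h_*)\subset\RP^4$ contains no line.
\end{theorem}

Before giving the proof we explain the formula. The function $|y|$ is the support function of a family of flat discs in $\R^3$. It fails to be strictly convex in two ways. As a function of $u$, it is constant along the kernel of $u\mapsto y$. As a function of $x$, it is piecewise linear when the determinant
$$\Delta:=\alpha^2-|\beta|^2$$
vanishes. The function $w$ is affine in exactly these directions. For the first this is visible from \eqref{eq:w}. For the second, one checks that $w=\beta^2x/\alpha$ when $\Delta=0$ and $u\neq0$.

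So $w$ is almost invisible to convexity once a large multiple of $|y|$ is added. Yet on the set $\{y=0,\ |x|=1\}$ we have $w=\alpha x^5$, and no bilinear form restricts there to a fifth harmonic. The next lemma makes the first of these statements quantitative.

\begin{lemma}\label{lem:computation}
Fix $u$ with $\Delta\neq0$. Let $x=e^{i\theta}$ and $r=|y|$, and use primes for derivatives in $\theta$. Then $r>0$ and
$$r''+r=\frac{\Delta^2}{r^3}\qquad\text{and}\qquad|w''+w|\le\frac{8\Delta^2}{r^3}+\frac{16|\Delta|}{r}.$$
\end{lemma}

\begin{proof}
We have $r\ge\bigl||\alpha|-|\beta|\bigr|>0$, so we may write $y=re^{i\varphi}$. From $y'=i(\alpha x-\beta\bar x)$ we get
\begin{equation}\label{eq:yidentities}
y''=-y,\qquad \Im(\bar yy')=\Delta,\qquad iy'-y=-2\alpha x.
\end{equation}
In polar coordinates, the first two of these say
\begin{equation}\label{eq:polar}
r^2\varphi'=\Delta,\qquad 2r'\varphi'+r\varphi''=0,\qquad r''+r=r\varphi'^2=\frac{\Delta^2}{r^3}.
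\end{equation}
This proves the first statement.

Now put $Y=y^2/\bar y=re^{3i\varphi}$, so that $w=x^2Y-\beta x^3$. Since $x'=ix$,
\begin{equation}\label{eq:wsecond}
w''+w=x^2(Y''+Y)+4x^2(iY'-Y+2\beta x).
\end{equation}
By \eqref{eq:polar},
\begin{equation}\label{eq:Ysecond}
Y''+Y=\bigl(r''+r-9r\varphi'^2+3i(2r'\varphi'+r\varphi'')\bigr)e^{3i\varphi}=-\frac{8\Delta^2}{r^3}e^{3i\varphi}.
\end{equation}
For the other term in \eqref{eq:wsecond}, write $Y=e^{2i\varphi}y$. Then
$$Y'=e^{2i\varphi}y'+\frac{2i\Delta}{r}e^{3i\varphi},$$
and the last identity in \eqref{eq:yidentities} gives
$$iY'-Y+2\beta x=-2x(\alpha e^{2i\varphi}-\beta)-\frac{2\Delta}{r}e^{3i\varphi}.$$
But $\alpha y-\beta\bar y=\Delta x$, and dividing by $\bar y$ yields $\alpha e^{2i\varphi}-\beta=\Delta xe^{i\varphi}/r$. Hence
\begin{equation}\label{eq:Yfirst}
iY'-Y+2\beta x=-\frac{2\Delta}{r}\bigl(x^2e^{i\varphi}+e^{3i\varphi}\bigr).
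\end{equation}
Substituting \eqref{eq:Ysecond} and \eqref{eq:Yfirst} into \eqref{eq:wsecond} gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
The function $h_*$ is continuous and positively homogeneous in each variable. It satisfies \eqref{eq:symmetry}, since $w$ is odd in each variable and the other two terms are even in each variable.\medskip

{\bf Step 1: } $h_*$ is convex in $u$.\medskip

Fix $x=e^{i\theta}$. Then
$$h_*=f(y)-\Re(\beta x^3)+\tfrac12|u|\quad\text{where}\quad f(y)=264|y|+\Re(x^2y^2/\bar y).$$
On the unit circle $f(e^{i\varphi})=264+\cos(3\varphi+2\theta)$. So
$$\partial_\varphi^2f+f=264-8\cos(3\varphi+2\theta)>0,$$
and $f$ is convex by \eqref{eq:circle}. As $y$ and $\Re(\beta x^3)$ are linear in $u$, the claim follows.\medskip

{\bf Step 2: } $h_*$ is convex in $x$.\medskip

By continuity we may assume $\Delta\neq0$, so $G(\theta)=h_*(e^{i\theta},u)$ is smooth. Lemma \ref{lem:computation} gives
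$$G''+G\ge\frac{256\Delta^2}{r^3}-\frac{16|\Delta|}{r}+\frac{|u|}{2}=\frac1r\left(\frac{16|\Delta|}{r}-\frac r2\right)^2-\frac r4+\frac{|u|}{2}.$$
Since $r\le|\alpha|+|\beta|\le\sqrt2\,|u|$, the right hand side is positive. Thus $h_*\in\CC_{2,3}$.\medskip

{\bf Step 3: } $\A(h_*)$ contains no line.\medskip

Let $\zeta=e^{2\pi i/5}$, and for $j=0,\ldots,4$ set
$$x_j=\zeta^j\quad\text{and}\quad u_j=(-1,\zeta^{2j}).$$
At $(x_j,u_j)$ we have $y=0$ and $w=-\zeta^{5j}=-1$. Therefore
$$h_*(x_j,u_j)=-1+\frac{\sqrt2}{2}<0.$$

On the other hand, every real bilinear form on $\R^2\times\R^3$ can be written as
$$B(x,u)=\Re(c_0\alpha x+c_1\beta x+c_2\beta\bar x)\quad\text{with } c_0,c_1,c_2\in\C.$$
As $\sum_j\zeta^j=\sum_j\zeta^{3j}=0$, we get $\sum_jB(x_j,u_j)=0$. So no bilinear form lies below $h_*$, and Proposition \ref{prop:duality} completes the proof.
\end{proof}

\section{Higher Dimensions}\label{sec:higher}

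\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $n\ge2$ and $m\ge3$. Let $P:\R^n\to\R^2$ and $P':\R^m\to\R^3$ be the coordinate projections. Then $h(x,u)=h_*(Px,P'u)$ lies in $\CC_{n,m}$ by Lemma \ref{lem:operations}. A bilinear form below $h$ would restrict on $\R^2\times\R^3$ to one below $h_*$, so there is none. By Proposition \ref{prop:duality}, $\A(h)$ contains no subspace of dimension $n-1$.

The remaining case is $n\ge3$ and $m=2$. It follows by exchanging $x$ and $u$, which does not affect the existence of a bilinear form below $h$.

As for the cases in which the conjecture holds, if $n=1$ we let $T(1)$ be any point of $A_1$. If $m=1$, the Hahn-Banach Theorem gives a linear $T$ with $Tx\le h(x,1)$, and then also $-Tx\le h(-x,1)=h(x,-1)$. The case $n=m=2$ is the main theorem of \cite{KNline}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arnold}]
Apply Proposition \ref{prop:smoothing} to the set given by Theorem \ref{thm:main}, and then apply Proposition \ref{prop:hypersurface}.
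\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nolines}]
Identify $\R^n$ with the real polynomials of degree at most $n-1$. For $j=1,\ldots,2n-3$ define $P_j:\R^n\to\R^2$ by
$$P_jf=(f(j),f'(j)).$$
Any two-dimensional subspace $E\subset\R^n$ has a basis $f,g$ consisting of polynomials of different degrees. Their Wronskian $fg'-f'g$ is non-zero and has degree at most $2n-4$. So it does not vanish at some $j$, and for this $j$ the map $P_j|_E$ is an isomorphism.

Since $m\ge3(2n-3)$, we can choose disjoint blocks $u^{(j)}\in\R^3$ of the coordinates of $u\in\R^m$. Consider the Minkowski sum
$$h(x,u)=\sum_{j=1}^{2n-3}h_*(P_jx,u^{(j)})\in\CC_{n,m}.$$
Suppose that \eqref{eq:minorant} holds for some two-dimensional $E$, and choose $j$ as above. Restricting to those $u$ supported in the $j$-th block, and identifying $E$ with $\R^2$ by $P_j$, we obtain a bilinear form below $h_*$. This contradicts Theorem \ref{thm:example}, so $\A(h)$ contains no line. Propositions \ref{prop:smoothing} and \ref{prop:hypersurface} give the smooth statement.
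\end{proof}

\section{Harmonic Interpolation}\label{sec:harmonic}

\subsection{The Canonical Linear Map}

Let $d\sigma$ denote the uniform probability measure on a sphere. The Steiner point of a compact convex $K\subset\R^m$ with support function $h_K$ is
$$\st(K)=m\int_{S^{m-1}}h_K(\theta)\,\theta\,d\sigma(\theta).$$
The support function of $\widehat A_x$ is $\int h(\tau,u)\,d\mu_x(\tau)$, and the harmonic measure of the ball is
$$d\mu_x(\tau)=\frac{1-|x|^2}{|x-\tau|^n}\,d\sigma(\tau).$$
This density has gradient $n\tau$ at $x=0$. So the differential $T_h$ of $x\mapsto\st(\widehat A_x)$ at the origin is given by
\begin{equation}\label{eq:Th}
\langle T_hx,u\rangle=nm\iint h(\tau,\theta)\langle\tau,x\rangle\langle\theta,u\rangle\,d\sigma(\tau)\,d\sigma(\theta).
\end{equation}

\subsection{The Error Estimate}

Write $h=e+g$, where
$$e(x,u)=\tfrac12\bigl(h(x,u)+h(-x,u)\bigr)\quad\text{and}\quad g(x,u)=\tfrac12\bigl(h(x,u)-h(-x,u)\bigr).$$
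By \eqref{eq:symmetry}, $e$ is even in each variable and $g$ is odd in each variable. In particular $e$ contributes nothing to \eqref{eq:Th}.

\begin{proposition}\label{prop:error}
If $h$ is $\eta$-pinched and $N=\min\{n,m\}$, then for all unit vectors $x$ and $u$
$$|\langle T_hx,u\rangle-g(x,u)|\le\eta\left(1+\log2+\tfrac12\log N\right).$$
\end{proposition}

\begin{proof}
The statement is symmetric in $x$ and $u$, so assume $N=n$. Let $\omega$ and $\omega'$ be independent and uniformly distributed on the unit spheres of $x^\perp$ and $u^\perp$. For $s,t\in[0,\pi/2]$ set
$$\psi(s,t)=\mathbb E\,g(x\sin s+\omega\cos s,\ u\sin t+\omega'\cos t).$$
As $g$ is odd in each variable, $\psi(0,t)=\psi(s,0)=0$. By \eqref{eq:circle} and the pinching,
$$|\psi_{ss}+\psi|\le\eta\quad\text{and}\quad|\psi_{tt}+\psi|\le\eta.$$

For $s,t>0$ put
$$q(s,t)=\frac{\psi(s,t)}{\sin s\sin t},$$
so that $q(\pi/2,\pi/2)=g(x,u)$. The function $\psi_s\sin s-\psi\cos s$ vanishes at $s=0$ and has $s$-derivative $(\psi_{ss}+\psi)\sin s$. It is therefore bounded in absolute value by $\eta(1-\cos s)$. This and the same argument in $t$ give
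$$|q_s|\le\frac{\eta}{(1+\cos s)\sin t}\quad\text{and}\quad|q_t|\le\frac{\eta}{(1+\cos t)\sin s}.$$

Suppose $s\le t$ and let $z=\tan(t/2)$. Integrating from $(s,t)$ to $(t,t)$, and then along the diagonal to $(\pi/2,\pi/2)$, we find
$$|q(s,t)-g(x,u)|\le\eta\,\frac{1+z^2}{2}+\eta\left(\log\frac1z+\frac{1-z^2}{2}\right)\le\eta\left(1+\log\frac{2}{\sin t}\right).$$
When $t\le s$ the same bound holds with $s$ in place of $t$. So in both cases
\begin{equation}\label{eq:qbound}
|q(s,t)-g(x,u)|\le\eta\left(1+\log\frac{2}{\sin s}\right).
\end{equation}

Now let $\tau$ and $\theta$ be independent and uniformly distributed on their spheres, and define $s$ and $t$ by $\sin s=|\langle\tau,x\rangle|$ and $\sin t=|\langle\theta,u\rangle|$. Using the oddness of $g$ once more, \eqref{eq:Th} becomes
$$\langle T_hx,u\rangle=\mathbb E\bigl[(n\sin^2s)(m\sin^2t)\,q(s,t)\bigr].$$
The weights $n\sin^2s$ and $m\sin^2t$ are independent and each has mean one. By Jensen's inequality for the first weight,
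$$\mathbb E\left[(n\sin^2s)\log\frac1{\sin s}\right]\le\frac12\log\mathbb E\left[\frac{n\sin^2s}{\sin^2s}\right]=\frac12\log n.$$
Averaging \eqref{eq:qbound} against the two weights gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinching}(1)]
Let $x$ and $u$ be unit vectors, and let $G$ be the restriction of $h(\cdot,u)$ to a great circle starting at $x$. Integrating by parts,
$$2e(x,u)=G(0)+G(\pi)=\int_0^\pi(G''+G)\sin\theta\,d\theta\ge2(1-\eta).$$
So Proposition \ref{prop:error} gives
$$h(x,u)-\langle T_hx,u\rangle\ge1-\eta\left(2+\log2+\tfrac12\log N\right).$$
This is non-negative when $\eta\le2/(6+\log N)$, which proves \eqref{eq:minorant} for $T_h$.
\end{proof}

\section{Sharpness of the Pinching}\label{sec:sharp}

The logarithm in Proposition \ref{prop:error} reflects the fact that bounds on $\psi_{ss}$ and $\psi_{tt}$ do not bound $\psi_{st}$. To see that it cannot be removed, we place the standard example of this phenomenon in each coordinate. With $N=\min\{n,m\}$ set
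$$\gamma(a,b)=ab\log\bigl(1+N^2(a^2+b^2)\bigr)$$
and
$$g(x,u)=|x||u|\sum_{i=1}^N\gamma\left(\frac{x_i}{|x|},\frac{u_i}{|u|}\right).$$
Then $g$ is smooth for $x,u\neq0$, and it is odd and homogeneous of degree one in each variable.

\begin{lemma}\label{lem:KP}
For unit vectors $x$ and $u$, all eigenvalues of $\Hess_xg|_{x^\perp}$ and $\Hess_ug|_{u^\perp}$ have absolute value at most $13/4$.
\end{lemma}

\begin{proof}
Put $R=N^{-2}+a^2+b^2$. Then
$$a\gamma_a-\gamma=\frac{2a^3b}{R}\quad\text{and}\quad\gamma_{aa}=\frac{2ab(3R-2a^2)}{R^2}.$$
As $2|ab|\le R$, the first of these has absolute value at most $a^2$.

For the second, let $c=2a^2/R-1\in[-1,1]$. Then $b^2/R\le(1-c)/2$, so the arithmetic-geometric mean inequality gives
$$\gamma_{aa}^2\le(1-c^2)(2-c)^2=\tfrac18(2-2c)(4+4c)(2-c)^2\le\tfrac18\left(\tfrac{5}{2}\right)^4<\left(\tfrac94\right)^2.$$
Thus for a unit vector $v\perp x$, by \eqref{eq:circle},
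$$\bigl|\Hess_xg(v,v)\bigr|=\left|\sum_{i=1}^N\gamma_{aa}(x_i,u_i)v_i^2-\sum_{i=1}^N(a\gamma_a-\gamma)(x_i,u_i)\right|\le\frac94+1.$$
The estimate in $u$ is the same, as $\gamma$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinching}(2)]
Let $\eta=7/\log N$, which is less than $1$ since $N\ge1100>e^7$. By Lemma \ref{lem:KP}, the function
$$h(x,u)=|x||u|+\frac{4\eta}{13}\,g(x,u)$$
lies in $\CC_{n,m}$ and is $\eta$-pinched.

Regard $\R^N$ as a coordinate subspace of both $\R^n$ and $\R^m$. Let $e_1,\ldots,e_N$ be its standard basis, and let $v$ range over the $2^N$ vectors $N^{-1/2}(\pm1,\ldots,\pm1)$. Then
$$g(v,v)=\log(1+2N)\quad\text{and}\quad g(e_i,-e_i)=-\log(1+2N^2).$$

Suppose a bilinear form $B$ lies below $h$. The average of $B(v,v)$ over all $v$ equals the average of $B(e_i,e_i)$ over all $i$. Averaging the inequalities $B(v,v)\le h(v,v)$ and $B(e_i,-e_i)\le h(e_i,-e_i)$ and adding them, we obtain
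$$0\le2-\frac{4\eta}{13}\log\frac{1+2N^2}{1+2N}\le2-\frac{28}{13}\cdot\frac{\log(N-\frac12)}{\log N}.$$
The right hand side is negative for $N\ge1100$. So there is no such $B$, and Proposition \ref{prop:duality} completes the proof.
\end{proof}

\end{document}
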